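# Monotone vortex columns can be unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** A vortex column without axial flow whose vorticity is positive and radially decreasing satisfies both of Rayleigh's stability criteria. Gallay and Smets asked whether such a vortex must be stable under three-dimensional perturbations. We show that the answer is no. Smooth counterexamples exist in every Fourier sector not covered by Rayleigh's criteria, and a sum of two Gaussians is already a counterexample. Unstable profiles are open and dense among monotone profiles in the $C^1$ topology. They accumulate at the Lamb–Oseen vortex in $C^{1,\alpha}$ for every $\alpha<1$, which is sharp for compactly supported perturbations.

## 1. The problem and the results

A vortex column is a steady solution $r\Omega(r)e_\theta$ of the incompressible Euler equations in $\mathbb R^3$. Its vorticity is $W(r)e_z$, where
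$$W=r\Omega'+2\Omega,\qquad \Omega=\frac1{r^2}\int_0^r sW\,ds,\qquad \Omega'=\frac1{r^3}\int_0^r s^2W'\,ds. \tag{1}$$
Let $\mathcal M$ be the set of $W\in C^1([0,\infty))$ with bounded derivative such that
$$W>0,\qquad W'(0)=0,\qquad W'<0\ \text{ on }(0,\infty),\qquad \int_0^\infty rW\,dr<\infty .$$
The displayed conditions are assumption H1 of [GS1]. For $W\in\mathcal M$, the angular velocity $\Omega$ is positive and strictly decreasing, and Rayleigh's function $\Phi=2\Omega W$ is positive.

### Previous results

Consider perturbations proportional to $e^{i(m\theta+kz-mct)}$. Their study goes back to Kelvin [K]. For $W\in\mathcal M$ the following is known.

* Rayleigh's criteria of 1880 and 1917 exclude growing modes with $k=0$ and with $m=0$.
* Howard and Gupta [HG] excluded growing modes when $k^2J/m^2\ge\frac14$ everywhere, where $J=\Phi/\Omega'^2$.
* Gallay and Smets [GS1, Theorem 1.3] proved spectral stability for all $m\in\mathbb Z$ and $k\ne0$ under an extra assumption, **H2**: $J'<0$ on $(0,\infty)$, and $rJ'\to0$ at infinity. They verified H2 for the Lamb–Oseen vortex $W=2e^{-r^2}$. In [GS2] they deduced subexponential bounds for the linearized evolution.

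The general question is stated in [GS1]:

> When the vorticity profile is monotone and Rayleigh's condition is satisfied, are columnar vortices stable against three-dimensional perturbations with no particular symmetry?

The authors note that no instability of such a vortex had been observed experimentally or numerically, and that "there is no evidence that assumption H2 is more than a technical limitation". The instabilities of monotone vortices that I know of require an additional ingredient, such as axial flow [AO], a free surface [F], or stratification [PB].

### New results

By symmetry we take $m\ge1$ and $k\neq0$. For $\psi=ru_r$, the linearized Euler equations reduce to the classical equation [HG, GS1]
$$(p\psi')'=V\psi,\qquad V=\frac1r+\frac g\sigma-\frac h{\sigma^2},\qquad \sigma=\Omega-c, \tag{2}$$
where
$$D=m^2+k^2r^2,\qquad p=\frac rD,\qquad g=\Big(\frac WD\Big)',\qquad h=\frac{k^2}{m^2}\,p\,\Phi .$$

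A number $c$ outside the closed range of $\Omega$ is an *eigenvalue* if (2) has a nonzero solution of finite *energy* $\int(p|\psi'|^2+|\psi|^2/r)\,dr$. We call $W$ *unstable in the sector $(m,k)$* if there is an eigenvalue with $\operatorname{Im}c>0$. Such an eigenvalue gives a solution of the linearized Euler equations that grows like $e^{mt\operatorname{Im}c}$ and has finite kinetic energy and enstrophy per unit length (§2).

Real eigenvalues $c>\Omega(0)$ are called *Kelvin speeds*. In every sector they accumulate at $\Omega(0)$ (Lemma 5).

A *core* is a nonnegative, nonincreasing function $w\in C^2([0,\infty))$ with $w'(0)=0$, $w'$ bounded, and $\int\rho w\,d\rho<\infty$. Its angular velocity, defined as in (1), is denoted $\omega$. If $W\in\mathcal M$, then
$$W_\ell(r)=W(r)+w(r/\ell)$$
also belongs to $\mathcal M$. Its angular velocity is $\Omega(r)+\omega(r/\ell)$.

**Theorem 1.** *Let $W\in\mathcal M\cap C^2$, $m\ge1$ and $k\ne0$, and let $c_*$ be any Kelvin speed of $W$. Let $w$ be a core such that, for some $\rho_*>0$,*
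$$\Omega(0)+\omega(\rho_*)=c_*,\qquad w'(\rho_*)<0 .$$
*If $m=1$, assume also that $|w'(\rho_*)|\ge8|\omega'(\rho_*)|$. Then $W_\ell$ is unstable in the sector $(m,k)$ for all small $\ell>0$. More precisely, it has an eigenvalue $c_\ell\to c_*$ with*
$$\operatorname{Im}c_\ell=(\gamma+o(1))\,\ell^{\nu},\qquad \gamma>0,\qquad \nu=\begin{cases}2m,&m\ge2,\\ 6,&m=1.\end{cases}$$

**Corollary 2.**

1. *Fix $A>0$, $m\ge2$, $k\ne0$ and $N\ge1$. For all small $\ell$, the profile*
$$2e^{-r^2}+Ae^{-r^2/\ell^2}$$
*has at least $N$ unstable eigenvalues in the sector $(m,k)$.*
2. *For small $\ell$, this vortex $\bar u$ is nonlinearly unstable on $\mathbb R^2\times(\mathbb R/\mathbb Z)$. That is, given $q\in(1,2)$ and $n\ge2$, there is $\delta>0$ such that some Euler solutions, with initial vorticity arbitrarily close to $\operatorname{curl}\bar u$ in $L^q\cap H^n$, reach $\|u-\bar u\|_{L^\infty}\ge\delta$.*
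3. *Fix any $m\ge1$ and $k\ne0$. Every $W\in\mathcal M\cap C^2$ can be made unstable in the sector $(m,k)$ by adding a smooth core with arbitrarily small amplitude and support.*

**Theorem 3.** *Fix $m\ge2$.*

1. *The profiles that are unstable in the sector $(m,k)$ for some $k\neq0$ form an open dense subset of $\mathcal M$ for the norm $\|W\|_\infty+\|W'\|_\infty$.*
2. *Let $W\in\mathcal M$, and suppose that $W''(0)$ exists and is negative. There is a smooth compactly supported core $f$, constant near $0$, such that $W+L^2f(r/L)$ is unstable for all small $L>0$. These perturbations are bounded in $C^2$ and tend to $0$ in $C^{1,\alpha}$ for every $\alpha<1$.*
3. *For every $R$ there is $\varepsilon>0$ such that $2e^{-r^2}+f$ is spectrally stable whenever $\operatorname{supp}f\subset[0,R]$, $f'(0)=0$ and $\|f\|_{C^2}<\varepsilon$.*

Part 3 is a short consequence of [GS1]. It shows that the regularity in part 2 is optimal.

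### Method and credits

Equation (2) is of Taylor–Goldstein type. The approach comes from the analysis of stratified Couette flow by Coti Zelati and Nualart [CN], from which we take two ideas.

* Oscillation of the Wronskian produces neutral eigenvalues that accumulate at the edge of the continuous spectrum.
* In the limiting absorption principle, the Wronskian is controlled by the phases that the singular solutions acquire across the critical layer.

In [CN] these phases show that the Wronskian does not vanish. Here we use their sign to force a zero. A thin core extends the continuous spectrum past a Kelvin speed, and the resulting critical layer pushes that eigenvalue into the upper half-plane.

The substitution $\psi=\sigma^dv$ is due to Howard [H], the flux jump at a critical layer to Miles [M2], and the winding argument follows Penrose [P]. The mechanism is analogous to the generation of water waves by wind [M1] and to corotation instabilities of discs [NGG]. See [WLM] for the energy signs of Kelvin waves.

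## 2. The differential equation

For Theorem 3 we also need a *model problem*. It is equation (2) with $m\ge2$ and
$$D=m^2,\quad p=r/m^2,\quad g=W'/m^2,\quad h=\Lambda p,\quad W=-4r^2,\quad \Omega=-r^2. \tag{3}$$
Here $\Lambda=4\beta(\beta+1)$, and $\beta>m$ solves $\beta(\beta-m)=2$. Direct substitution shows that $c_*=1$ is an eigenvalue, with eigenfunction $r^m(1+r^2)^{-\beta}$. Adding a core to the model changes $W$, $\Omega$ and $g$, but leaves $h$ unchanged.

**We prove Theorem 1 for the Euler problem and the model problem together.** Throughout, $\Pi=p\psi'$.

### The solution regular at the axis

Put $X=r^{-m}(\psi,m\Pi)^T$ and $e=(1,1)^T$. Equation (2) becomes
$$X'=\frac mr\begin{pmatrix}-1&1\\1&-1\end{pmatrix}X+BX,\qquad B=\begin{pmatrix}0&(D-m^2)/(mr)\\ m(g/\sigma-h/\sigma^2)&0\end{pmatrix}. \tag{4}$$
For $B=0$ the propagator is $T(r,s)=P_++(s/r)^{2m}P_-$, where $P_\pm$ are the orthogonal projections onto $(1,\pm1)^T$. In particular $\|T(r,s)\|\le1$ for $s\le r$.

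On any interval $[0,r_0]$ where $\sigma\ne0$, the Volterra equation
$$X(r)=e+\int_0^rT(r,s)B(s)X(s)\,ds$$
defines a solution $\psi_-\sim r^m$. It is holomorphic in $c$ and depends continuously on $B\in L^1(0,r_0)$.

### The solution at infinity

**Lemma 4.** *Suppose that on $[r_0,\infty)$*
$$0<p\le r,\qquad \operatorname{Re}V\ge\frac1{2r}. \tag{5}$$
*Then there is a unique finite-energy solution $\psi_+$ on $[r_0,\infty)$ with $\psi_+(r_0)=1$. The number $M=\Pi_+(r_0)$ has negative real part, and the energy is at most $2|M|$. Among coefficients satisfying (5), $M$ depends continuously on $(1/p,V)\in L^1_{\rm loc}$ and holomorphically on $c$. It is real when $V$ is real.*

*Proof.* For a nonzero solution, $G=\operatorname{Re}(\bar\psi\Pi)$ satisfies
$$G'=|\Pi|^2/p+\operatorname{Re}V\,|\psi|^2>0.$$
So a solution vanishing at $R>r_0$ has $G<0$ on $[r_0,R)$. Normalize its Cauchy data at $r_0$ to have length one, and let $R\to\infty$ along a subsequence. The limit is a nonzero solution with $G\le0$, and hence $G<0$, on $[r_0,\infty)$. It has no zeros, and its energy is at most $-2G(r_0)$.

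A finite-energy solution has $\psi,\Pi\in L^2(dr/r)$. The constant Wronskian of two such solutions is therefore integrable for $dr/r$, so it vanishes. This proves uniqueness.

The condition $G\le0$ passes to limits. Compactness of the normalized Cauchy data and uniqueness then give continuity. Finally, $M$ is the pointwise limit of the ratios $\Pi(r_0)/\psi(r_0)$ for the solutions vanishing at $R$. These ratios are holomorphic in $c$ with negative real part, so $M$ is holomorphic by Montel's theorem. ∎

The same Wronskian argument shows that a solution of finite energy near $0$ is a multiple of $\psi_-$. Under (5), the eigenvalues are therefore the zeros of the Wronskian
$$\mathcal E(c)=\Pi_-(r_0,c)-M(c)\,\psi_-(r_0,c).$$

Since $g<0$, condition (5) holds wherever $\operatorname{Re}\sigma<0$ and $rh\le|\sigma|^2/2$. In the Euler problem, $rh\le\Phi/m^2\to0$ and $\Omega\to0$ at infinity. In the model, $rh/|\sigma|^2=O(r^{-2})$. Thus in both problems we can fix one $r_0$ that works for all $c$ with $\operatorname{Re}c\ge\Omega(0)$, both for $W$ and for all $W_\ell$ with $\ell\le1$.

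### From eigenvalues to Euler modes

Given an eigenfunction of the Euler problem, set $\zeta=\Pi-W\psi/(D\sigma)$ and
$$u_r=\frac\psi r,\qquad u_\theta=\frac{im\Pi}r+\frac{ik^2rW\psi}{mD\sigma},\qquad u_z=ik\zeta,\qquad P=-im\sigma\zeta .$$
Substitution gives $\operatorname{div}u=0$ and the linearized Euler equations
$$im\sigma u_r-2\Omega u_\theta=-P',\qquad im\sigma u_\theta+Wu_r=-\frac{im}rP,\qquad im\sigma u_z=-ikP .$$
Finite energy implies $u\in L^2(r\,dr)$. Both $u$ and $P$ are bounded near $r=0$, so the equations hold across the axis in the sense of distributions.

The vorticity $\varpi=\operatorname{curl}u$ satisfies
$$im\sigma\varpi=ikWu+r\Omega'\varpi_re_\theta-W'u_re_z .$$
This system is triangular, so $|\varpi|\le C(W+|W'|)|u|$. Since $W,W'\in L^1\cap L^\infty(r\,dr)$, it follows that
$$\varpi\in L^q(r\,dr)\qquad\text{for }1\le q\le2. \tag{6}$$

## 3. Kelvin waves

The next lemma is essentially known [GS1, §3.2]. We include a proof that does not use H2.

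**Lemma 5.** *For $W\in\mathcal M$, $m\ge1$ and $k\neq0$, there is a sequence of Kelvin speeds tending to $\Omega(0)$.*

*Proof.* Put $c=\Omega(0)+\varepsilon$ and $r=\varepsilon x$. We have $\Omega'(0)=g(0)=0$. Hence, as $\varepsilon\downarrow0$, the rescaled matrix $B$ converges locally uniformly to that of Bessel's equation
$$(x\psi')'=\Big(\frac{m^2}x-\frac{k^2\Phi(0)}{m^2}\,x\Big)\psi .$$
The regular solution of this equation changes sign infinitely often. So the number of zeros of $\psi_-$ in $(0,r_0)$ tends to infinity.

Let $\vartheta_-(r,c)$ be the continuous argument of $\Pi_-+i\psi_-$ that starts from $\arctan m$ at $r=0$. It crosses multiples of $\pi$ only upwards. Therefore $\vartheta_-(r_0,c)\to\infty$ as $c\downarrow\Omega(0)$.

The argument $\vartheta_+(c)$ of $M(c)+i$ is continuous and lies in $(\pi/2,\pi)$. Hence $\vartheta_-(r_0,c)-\vartheta_+(c)\in\pi\mathbb Z$ along a sequence $c\downarrow\Omega(0)$. These values of $c$ are eigenvalues. ∎

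Let $c_*$ be a Kelvin speed of either problem, and put $\psi_*=\psi_-(\cdot,c_*)$. By Lemma 4, $\psi_*(r_0)\ne0$. So
$$F_0(c)=\frac{\Pi_-(r_0,c)}{\psi_-(r_0,c)}-M(c)$$
is holomorphic near $c_*$, is real for real $c$, and vanishes at $c_*$.

**Lemma 6.** $F_0'(c_*)>0$.

*Proof.* Put $\tau=c_*-\Omega>0$. In both problems, the functions $r|g|/\tau^2$, $rh/\tau^3$ and $p|\Omega'|/\tau^2$ are bounded.

For real $c$ near $c_*$, let $\psi_c$ equal $\psi_-/\psi_-(r_0)$ on $(0,r_0]$ and $\psi_+$ on $[r_0,\infty)$. Green's identity on these two intervals gives
$$F_0(c)=\int_0^\infty(V_c-V_{c_*})\,\psi_c\,\psi_{c_*}\,dr .$$
The boundary terms at infinity vanish along a sequence, because $\psi,\Pi\in L^2(dr/r)$.

The functions $\psi_c$ are bounded in $L^2(dr/r)$ and converge locally uniformly, hence weakly, as $c\to c_*$. The quotients $r(V_c-V_{c_*})/(c-c_*)$ converge pointwise and boundedly. Therefore
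$$F_0'(c_*)=\frac{\mathcal N}{\psi_*(r_0)^2},\qquad \mathcal N=\int_0^\infty\Big(\frac g{\tau^2}+\frac{2h}{\tau^3}\Big)\psi_*^2\,dr .$$

Put $\chi=\psi_*/\tau$ and $b=(p\Omega')'-g$. By (1), $b=-(2\Omega/D)'$, which is positive in both problems. Equation (2) becomes
$$(p\tau^2\chi')'=(\tau^2/r+\tau b-h)\chi .$$
This gives the pointwise identity
$$\Big(g+\frac{2h}\tau\Big)\chi^2+\big(p(\tau\chi^2)'\big)'=2\tau\Big(p\chi'^2+\frac{\chi^2}r\Big)+b\chi^2 .$$
The boundary term $p(\tau\chi^2)'=2\psi_*\Pi_*/\tau+p\Omega'\psi_*^2/\tau^2$ vanishes at $0$ and tends to zero along a sequence $r\to\infty$. Integrating the identity gives $\mathcal N>0$. ∎

## 4. Limiting absorption in the core

Consider (2) for $W_\ell$ in the variable $\rho=r/\ell$, and put $\phi(\rho)=\ell^{-m}\psi_-(\ell\rho)$. In this section the letters $D,p,g,h,\sigma,V$ denote the rescaled coefficients:
$$U=\Omega(\ell\rho)+\omega(\rho),\qquad Z=W(\ell\rho)+w(\rho),\qquad \sigma=U-c,$$
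$$D=m^2+k^2\ell^2\rho^2,\qquad p=\frac\rho D,\qquad g=\Big(\frac ZD\Big)',\qquad h=\frac{2k^2\ell^2}{m^2}\,p\,UZ .$$
In the model, $D=m^2$ and $h=\ell^2\Lambda p$. With $\Pi=p\phi'$, the equation is
$$\Pi'=V\phi=\Big(\frac1\rho+\frac g\sigma-\frac h{\sigma^2}\Big)\phi,\qquad \phi\sim\rho^m\ \text{ as }\rho\to0 . \tag{7}$$
It also makes sense at $\ell=0$, where it is the planar Rayleigh equation of the core.

Fix an interval $I=[\rho_1,\rho_2]$, with $\rho_*$ in its interior, on which $w'<0$. By (1), $\omega'<0$ on $I$. Let
$$K=\{c:\ |c-c_*|\le\delta,\ \operatorname{Im}c\ge0\},\qquad 0\le\ell\le\ell_0 .$$
The constants $\delta$ and $\ell_0$ are small and will be reduced finitely many times.

There is a unique $\rho_c$ with $U(\rho_c)=\operatorname{Re}c$. It depends continuously on $(c,\ell)$ and stays away from the endpoints of $I$. Uniformly in $(c,\ell)$,
$$|\sigma|\ge|\rho-\rho_c|/C\ \text{ on }I,\qquad |\sigma|\ge1/C\ \text{ off }I. \tag{8}$$
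Moreover, $Z$ is bounded in $C^2(I)$. Since $\rho U'=Z-2U$, the function $U$ is bounded in $C^3(I)$.

**Proposition 7.**

1. *For each $\rho\ge\rho_2$, the pair $(\phi,\Pi)(\rho)$ extends from $\operatorname{Im}c>0$ to a continuous function of $(c,\ell)\in K\times[0,\ell_0]$.*
2. *For real $c\in K$, the flux $j(c,\ell)=\operatorname{Im}(\bar\phi\,\Pi)$ is independent of $\rho\ge\rho_2$. There is a continuous function $j_*>0$ such that $\ell^{2m-\nu}j(c,\ell)\to-j_*(c)$ uniformly as $\ell\to0$.*

*Proof.* **Step 1: removing the singularity, uniformly in $\ell$.** Let $d\in[0,\frac18]$ be the small root of
$$d(1-d)=\frac{h}{pU'^2}(\rho_c).$$
Then $d=0$ for $\ell=0$, and $d>0$ for $\ell>0$. Define powers of $\sigma$ using $\arg\sigma\in[-\pi,0]$, and write $\phi=\sigma^dv$. Equation (7) becomes $(p\sigma^{2d}v')'=Qv$, where
$$Q=\sigma^{2d}\Big[\frac1\rho+\frac{g-d(pU')'}\sigma+\frac n{\sigma^2}\Big],\qquad n=d(1-d)pU'^2-h,\qquad n(\rho_c)=0 .$$
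Introduce the real constants
$$\alpha=\frac{g-d(pU')'}{U'}(\rho_c),\qquad n_1=\frac{n'}{U'^2}(\rho_c),\qquad \mu=\alpha+n_1,$$
and the function
$$S=\mu\,\frac{\sigma^{2d}-1}{2d}-\frac{i\,n_1\operatorname{Im}c}{1-2d}\,\sigma^{2d-1}.$$
The quotient $(\sigma^{2d}-1)/(2d)$ equals $\log\sigma\int_0^1\sigma^{2dt}dt$, which also defines it at $d=0$. Since $\operatorname{Im}c\le|\sigma|$, we have $|S|\le C(1+|\log|\rho-\rho_c||)$ on $I$.

Differentiating $S$ gives
$$E:=Q-S'=\sigma^{2d}\Big[\frac1\rho+\frac{g-d(pU')'-\alpha U'}\sigma+\frac{n-n_1U'\,(U-\operatorname{Re}c)}{\sigma^2}\Big].$$
The last two numerators are $O(|\rho-\rho_c|)$ and $O(|\rho-\rho_c|^2)$ respectively. By (8), $E$ is uniformly bounded on $I$.

With $\xi=p\sigma^{2d}v'-Sv$, the equation on $I$ is equivalent to
$$v'=\frac{Sv+\xi}{p\sigma^{2d}},\qquad \xi'=Ev-S\,\frac{Sv+\xi}{p\sigma^{2d}} . \tag{9}$$
The coefficients of (9) are bounded by $C|\rho-\rho_c|^{-1/4}(1+\log^2|\rho-\rho_c|)$, so they are bounded in $L^2(I)$. They are also continuous in $(c,\ell)$ at each $\rho\ne\rho_c$. By Vitali's convergence theorem, they are continuous from $K\times[0,\ell_0]$ to $L^1(I)$.

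The data at $\rho_1$ are continuous in $(c,\ell)$ by §2. Hence $(v,\xi)$ is jointly continuous on $I\times K\times[0,\ell_0]$, and it is uniformly $\frac12$-Hölder in $\rho$. Part 1 now follows from
$$\phi=\sigma^dv,\qquad \Pi=\sigma^{-d}(\xi+Sv)+d\,pU'\sigma^{d-1}v \tag{10}$$
and from the regularity of (7) for $\rho\ge\rho_2$.

**Step 2: an exact formula for the flux.** Let $c$ be real. All quantities are real for $\rho<\rho_c$, so $v_c=v(\rho_c)$ and $\xi_c=\xi(\rho_c)$ are real.

For $\rho>\rho_c$, equation (7) has real coefficients, so $\operatorname{Im}(\bar\phi\Pi)$ is constant. In that region $\sigma=|\sigma|e^{-i\pi}$, and (10) gives
$$j=\operatorname{Im}\big[e^{2\pi id}(\bar v\xi+S|v|^2)\big],\qquad \operatorname{Im}(e^{2\pi id}S)=-\mu\,\frac{\sin2\pi d}{2d}.$$
Letting $\rho\downarrow\rho_c$, we obtain
$$j=\frac{\sin2\pi d}{2d}\;v_c\,(2d\,\xi_c-\mu v_c). \tag{11}$$
At $\ell=0$ the first factor is $\pi$, and $\mu=w'(\rho_c)/(m^2\omega'(\rho_c))>0$.

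**Step 3: the case $m\ge2$.** By (11) and continuity, $j(c,\ell)\to j(c,0)=-\pi\mu v_c^2$ uniformly. It remains to show that $v_c=\phi(\rho_c)\ne0$ when $\ell=0$.

Put $\eta=\rho\sigma$. At $\ell=0$,
$$(\rho\phi')'=\Big(\frac{m^2}\rho+\frac{w'}\sigma\Big)\phi,\qquad(\rho\eta')'=\Big(\frac1\rho+\frac{w'}\sigma\Big)\eta .$$
Consequently, for $\rho<\rho_c$,
$$\rho(\phi'\eta-\phi\eta')=(m^2-1)\int_0^\rho\phi\,\sigma .$$
So $\phi/\eta$ increases as long as $\phi>0$, and therefore $\phi>0$ on $(0,\rho_c)$. By (9), $\phi'$ grows at most logarithmically at $\rho_c$. Letting $\rho\uparrow\rho_c$ gives
$$\rho_c^2\,|\omega'(\rho_c)|\,\phi(\rho_c)=(m^2-1)\int_0^{\rho_c}\phi\,\sigma>0 .$$

**Step 4: the case $m=1$** (Euler problem only). At $\ell=0$ we now have $\phi=\rho\sigma/s_0$, where $s_0=\sigma(0)>0$. Thus at $\ell=0$,
$$v_c=0,\qquad \xi_c=-\rho_c^2|\omega'(\rho_c)|/s_0 . \tag{12}$$
To use (11) we need the limit of $v_c/d$.

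For $\ell>0$ and $\eta=\rho\sigma$, the relation $\eta'=\sigma+Z-2U$ gives
$$(p\eta')'-V\eta=\frac{k^2\ell^2\rho^2N}\sigma,\qquad N=\frac{2UZ-\sigma^2}D+\frac{4U\sigma-2\sigma^2}{D^2}.$$
Multiply by $\phi$ and integrate over $(0,\rho_c)$. The boundary term $p(\eta'\phi-\eta\phi')$ vanishes at $0$. It also vanishes at $\rho_c$, by (10) and $d>0$. Hence $\int_0^{\rho_c}\rho^2N\sigma^{d-1}v\,d\rho=0$, that is,
$$\frac{v_c}d\int_0^{\rho_c}d\,\sigma^{d-1}\rho^2N\,d\rho=-\int_0^{\rho_c}\sigma^{d-1}\rho^2N\,(v-v_c)\,d\rho . \tag{13}$$

At $\ell=0$ we have $N=2UZ+\sigma(\sigma+4c)$. Define, at $\ell=0$,
$$\Phi_c=2UZ(\rho_c)>0,\qquad \mathcal I=\int_0^{\rho_c}\rho^3N\,d\rho .$$
Since $UZ$ is nonincreasing and $c>0$, we have $\mathcal I>\rho_c^4\Phi_c/4$.

Now let $\ell\to0$ in (13), with $c$ ranging over any convergent sequence.

* On $[\rho_1,\rho_c]$, the density $d\,\sigma^{d-1}|U'|=-(\sigma^d)'$ has total mass tending to $1$ and concentrates at $\rho_c$. The interval $[0,\rho_1]$ contributes $O(d)$. So the integral on the left tends to $\rho_c^2\Phi_c/|\omega'(\rho_c)|$.
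* By the Hölder bound, the integrand on the right is $O(|\rho-\rho_c|^{-1/2})$. So the right side tends to $-\mathcal I/s_0$.

Therefore, uniformly in $c$,
$$\frac{v_c}d\to-\frac{|\omega'(\rho_c)|\,\mathcal I}{s_0\rho_c^2\Phi_c},\qquad \frac d{\ell^2}\to\frac{k^2\Phi_c}{\omega'(\rho_c)^2}.$$
Inserting these limits and (12) into (11) gives
$$\frac{j(c,\ell)}{\ell^4}\to-\frac{\pi k^4\,\mathcal I\,(\mu\mathcal I-2\rho_c^4\Phi_c)}{s_0^2\,\rho_c^4\,\omega'(\rho_c)^2},\qquad \mu=\frac{w'(\rho_c)}{\omega'(\rho_c)} .$$
At $c=c_*$ we have $\mu\ge8$ by hypothesis, so $\mu\mathcal I>2\rho_c^4\Phi_c$. After reducing $\delta$, the limit is negative for all real $c\in K$. ∎

## 5. Proofs of Theorem 1 and Corollary 2

We return to the variable $r$. A subscript $\ell$ refers to $W_\ell$, and a subscript $0$ refers to $W$. Choose $\delta<c_*-\Omega(0)$ so small that, on the full disc $|c-c_*|\le\delta$, we have $\psi_{-,0}(r_0,c)\neq0$ and $c_*$ is the only zero of $F_0$.

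**Step 1: leaving the core.** Let $Y=\rho^{-m}(\phi,m\Pi)^T$, where $\phi$ solves (7) with $\ell=0$. For $\rho\ge\rho_2$, $Y$ solves (4) with $|B|\le C|w'|$, which is integrable. Duhamel's formula and $T(\rho,s)\to P_+$ show that
$$Y(\rho,c)\to a(c)\,e\qquad\text{as }\rho\to\infty,$$
uniformly on $K$, with $a$ continuous.

We claim that $a(c_*)\ne0$. For $m=1$ this is explicit: $a(c_*)=(\Omega(0)-c_*)/s_0$.

For $m\ge2$, the limit at infinity defines a linear functional on the two-dimensional space of solutions on $[\rho_2,\infty)$. It is real on real solutions. It is not identically zero, since the solution with $Y(R)=e$ has limit $e+O(w(R))$. Its kernel is therefore spanned by a real solution, and every element of the kernel has zero flux. Since $j(c_*,0)<0$, we conclude that $a(c_*)\ne0$.

Reduce $\delta$ so that $a\ne0$ on $K$.

**Step 2: convergence of the Wronskians.** Fix $R\ge\rho_2$. On $[\ell R,\infty)$, $|\sigma_\ell|$ is bounded below by (8). Since $w(r/\ell)/D$ is nonincreasing,
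$$\int_{\ell R}^\infty|g_\ell-g_0|\,dr=\int_{\ell R}^\infty\Big|\Big(\frac{w(r/\ell)}D\Big)'\Big|\,dr\le w(R).$$
The functions $\sigma_\ell$ and $h_\ell$ converge pointwise and boundedly on $(0,r_0]$. Hence
$$\limsup_{\ell\to0}\ \sup_{c\in K}\|B_\ell-B_0\|_{L^1(\ell R,\,r_0)}\le Cw(R).$$

By Proposition 7, $X_\ell(\ell R)\to Y(R)$ uniformly on $K$, while $X_0(\ell R)\to e$. Since $\|T\|\le1$, Gronwall's inequality on $[\ell R,r_0]$ gives
$$\limsup_{\ell\to0}\ \sup_K|X_\ell(r_0)-aX_0(r_0)|\le C\Big(\sup_K|Y(R)-ae|+w(R)\Big),$$
with $C$ independent of $R$. Letting $R\to\infty$ shows that $X_\ell(r_0)\to aX_0(r_0)$ uniformly on $K$. By Lemma 4, $M_\ell\to M_0$ uniformly as well.

It follows that for small $\ell$ the function
$$F_\ell(c)=\frac{\Pi_{-,\ell}(r_0,c)}{\psi_{-,\ell}(r_0,c)}-M_\ell(c)$$
is continuous on $K$ and holomorphic in its interior, and that $F_\ell\to F_0$ uniformly on $K$.

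For real $c$, the number $M_\ell(c)$ is real. Proposition 7 then gives, uniformly on the diameter of $K$,
$$\operatorname{Im}F_\ell(c)=\frac{\ell^{2m}j(c,\ell)}{|\psi_{-,\ell}(r_0,c)|^2}=-\ell^\nu\big(\lambda(c)+o(1)\big),\qquad \lambda=\frac{j_*}{|a|^2\,\psi_{-,0}(r_0)^2}>0 . \tag{14}$$

**Step 3: a zero in the upper half-plane.** Fix a small $t>0$. By Lemma 6 and Rouché's theorem, $F_0-it$ has exactly one zero in the full disc. This zero equals $c_*+it/F_0'(c_*)+O(t^2)$, so it lies in the interior of $K$.

For small $\ell$, the linear homotopy from $F_\ell$ to $F_0-it$ has no zero on $\partial K$. Indeed, on the diameter both functions have negative imaginary part. On the arc both are close to $F_0$, which does not vanish there.

By the argument principle, $F_\ell$ has exactly one zero $c_\ell$ in $K$, and $\operatorname{Im}c_\ell>0$. This zero is an eigenvalue of $W_\ell$. Uniform convergence gives $c_\ell\to c_*$.

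**Step 4: the growth rate.** The harmonic function $\operatorname{Im}(F_\ell-F_0)$ is given by (14) on the diameter and is $o(1)$ on the arc. The harmonic measure of $K$ seen from $c_\ell$ converges weakly to the point mass at $c_*$, and it gives the arc mass $O(\operatorname{Im}c_\ell)$. Since $F_\ell(c_\ell)=0$, we get
$$-\operatorname{Im}F_0(c_\ell)=-\ell^\nu\big(\lambda(c_*)+o(1)\big)+o(\operatorname{Im}c_\ell).$$
Because $F_0$ is real on the real axis, $\operatorname{Im}F_0(c_\ell)=(F_0'(c_*)+o(1))\operatorname{Im}c_\ell$. This proves Theorem 1, for both problems, with
$$\gamma=\frac{j_*(c_*)}{|a(c_*)|^2\,\mathcal N}.\qquad\blacksquare$$

**Proof of Corollary 2.**

1. For $w=Ae^{-\rho^2}$, we have $w'<0$ on $(0,\infty)$, and $\omega$ takes every value in $(0,A/2)$. By Lemma 5, the Lamb–Oseen vortex has infinitely many Kelvin speeds in $(1,1+A/2)$. Apply Theorem 1 to $N$ of them.

2. Take $m=2$ and $k=2\pi$. Albritton and Ożański [AO, Theorem 1.2] prove the stated conclusion for any vortex column $\bar u$ that satisfies three conditions:
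   * $\bar u$ and all its derivatives are bounded;
   * $|\operatorname{curl}\bar u|+r|\nabla\operatorname{curl}\bar u|\lesssim r^{-s}$ for some $s>0$;
   * the linearized vorticity equation has a growing mode $\varpi$ with $\varpi\in L^q$ and $\bar u\cdot\nabla\varpi\in L^q$.

   The first two are clear for our vortex. The third follows from part 1 and (6), since $\bar u\cdot\nabla=\Omega\,\partial_\theta$.

3. Choose a smooth compactly supported core $w$, constant near $0$, with $w(0)=1$ and $w'(1)\le-8$. By (1), $|\omega'(1)|\le1$. Given a Kelvin speed $c_*$, the multiple $(c_*-\Omega(0))\,w/\omega(1)$ satisfies the hypotheses of Theorem 1 with $\rho_*=1$. By Lemma 5, its amplitude can be made arbitrarily small. Then take $\ell$ small. ∎

## 6. Proof of Theorem 3

**Part 2.** Multiplying $W$ and $c$ by the same positive constant does not change (2). We may therefore assume $W''(0)=-8$, so that
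$$W'=-8r+o(r),\qquad\Omega=\Omega(0)-r^2+o(r^2).$$

Choose a smooth compactly supported core $w$, constant near $0$, with $\omega(1)=1$ and $w'(1)<0$. By §5 applied to the model (3), we can fix $\ell$ so that the model with the core $f=w(\cdot/\ell)$ has an isolated eigenvalue $c_1$ with $\operatorname{Im}c_1>0$.

Now consider the Euler problem for $W^L=W+L^2f(r/L)$, with angular velocity $\Omega^L$ and Rayleigh function $\Phi^L$. Rescale by
$$r=Lx,\qquad k=\kappa L,\qquad c=\Omega(0)+L^2\hat c,\qquad \kappa=m\sqrt\Lambda/W(0).$$
In the variables $x$ and $\hat c$, equation (2) keeps its form. Its coefficients are $\hat D=m^2+\kappa^2L^4x^2$, $\hat p=x/\hat D$, and
$$\hat\Omega=\frac{\Omega^L(Lx)-\Omega(0)}{L^2},\qquad \hat g=\frac1{L^2}\,\partial_x\frac{W^L(Lx)}{\hat D},\qquad \hat h=\frac{\kappa^2}{m^2}\,\hat p\,\Phi^L(Lx).$$
Recall that $\Phi(0)=W(0)^2$. As $L\to0$, these three functions converge locally uniformly on $[0,\infty)$ to
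$$-x^2+\omega(x/\ell),\qquad \frac{-8x+f'(x)}{m^2},\qquad \frac{\Lambda x}{m^2}.$$
These are the coefficients of the model with core $f$.

We check that (5) holds uniformly for $\hat c$ near $c_1$. Put $\theta_L(x)=\min(x^2,L^{-2})$. Since $\Omega(0)-\Omega(r)\ge\min(r^2,1)/C$, for large $x$ and small $L$ we have
$$\operatorname{Re}(\hat\Omega-\hat c)\le-\theta_L/C.$$
The functions $\Phi^L$ and $r^2\Phi^L$ are uniformly bounded, so $x\hat h\le C\theta_L$. Also $\hat g<0$. Thus (5) holds on a fixed half-line $[x_0,\infty)$ for all small $L$.

By §2, the Wronskians converge to that of the model, uniformly near $c_1$. Hurwitz's theorem gives eigenvalues $\hat c_L\to c_1$. Hence $W^L$ is unstable for all small $L$.

**Part 1, density.** Given $W\in\mathcal M$, let $0\le\chi_\varepsilon\le1$ be a smooth cutoff that equals $1$ near $0$ and is supported in $[0,\varepsilon]$. Define $\widetilde W$ by
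$$\widetilde W'=(1-\chi_\varepsilon)W'-\chi_\varepsilon r,\qquad \widetilde W=W\ \text{ on }[\varepsilon,\infty).$$
Then $\widetilde W\in\mathcal M$, $\widetilde W''(0)=-1$, and $\widetilde W\to W$ in $C^1$ as $\varepsilon\to0$. Apply part 2 to $\widetilde W$.

**Part 1, openness.** Suppose that $W$ has an eigenvalue $c_1$ with $\operatorname{Im}c_1>0$ in the sector $(m,k)$, and that $W_n\to W$ in $\mathcal M$. Work in the half-plane $\operatorname{Im}c>\frac12\operatorname{Im}c_1$, where $|\sigma_n|$ is bounded below.

For $r\ge1$ we have $r|g_n|\le C/r$ and $rh_n\le\Phi/m^2+o(1)$ as $n\to\infty$. So (5) holds with a common $r_0$ for all large $n$. By §2, $\mathcal E_n\to\mathcal E$ locally uniformly.

For large $\operatorname{Im}c$, we have $\operatorname{Re}V\ge1/(2r)$ on all of $(0,\infty)$. Then $\operatorname{Re}(\bar\psi_-\Pi_-)>0$ at $r_0$, whereas $\operatorname{Re}M<0$. So $\mathcal E$ is not identically zero. By Hurwitz's theorem, $W_n$ is unstable for large $n$.

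**Part 3.** By (1),
$$\frac{rJ'}J=\frac{r\Omega'}\Omega+\frac{rW'}W-\frac{2W'}{\Omega'}+6 . \tag{15}$$
For $W=2e^{-r^2}$, this function is negative on $(0,\infty)$, because H2 holds [GS1]. It tends to $-2$ at $0$ and to $-\infty$ at infinity. It is therefore bounded above by a negative constant.

The hypotheses on $f$ give $|f|\le C_R\varepsilon W$ and $|f'|\le C_R\varepsilon|W'|$. So $W+f\in\mathcal M$ for small $\varepsilon$. By (1), the relative changes in $\Omega$ and $\Omega'$ are also at most $C_R\varepsilon$.

The terms $r\Omega'/\Omega$ and $W'/\Omega'$ are bounded on $(0,\infty)$. The term $rW'/W$ is bounded on $[0,R]$ and is unchanged for $r>R$. Hence (15) changes by $O(\varepsilon)$ uniformly, and it remains negative for small $\varepsilon$. Gaussian decay gives $rJ'\to0$ at infinity. Thus $W+f$ satisfies H1 and H2, and [GS1, Theorem 1.3] gives spectral stability. ∎
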